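\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage[T1]{fontenc}
\usepackage{lmodern}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\upshape(\arabic*)}

\newcommand{\id}{\mathrm{id}}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\Pj}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\title[Elliptic domains are Zariski open in pseudoconvex domains]{Every Gromov elliptic domain is Zariski open in a pseudoconvex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Gromov elliptic domain in an arbitrary complex manifold is obtained from a pseudoconvex domain by deleting a closed analytic set of codimension at least two.
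This sharpens Kusakabe's theorem that elliptic domains are meromorphically pseudoconvex, and it is optimal: a domain in a Stein manifold is elliptic if and only if it is Oka and Zariski open in a Stein domain.
It follows that elliptic domains in Stein manifolds carry complete K\"ahler metrics, which answers a question of Kusakabe, and that a domain in $\C^n$, $n\geq2$, with compact complement is elliptic exactly when the complement is finite.
We also construct a domain in $\C^3$ which is subelliptic but not elliptic.
\end{abstract}

\maketitle

\section{Introduction}

In a Stein manifold, a domain is Stein precisely when it is pseudoconvex \cite{DG}.
The Oka property of a domain often goes with the opposite convexity.
For instance, removing a compact polynomially convex set from $\C^n$, $n\geq2$, leaves an Oka manifold \cite{K24}.
This paper determines what a domain must satisfy, beyond being Oka, in order to be elliptic in the sense of Gromov.

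A \emph{spray} on a complex manifold $\Omega$ is a holomorphic map $s:E\to\Omega$, defined on a holomorphic vector bundle over $\Omega$, with $s(0_x)=x$ for all $x$.
A family of sprays $s_j:E_j\to\Omega$ \emph{dominates at} $x$ if the subspaces $ds_j(E_{j,x})$ span $T_x\Omega$.
The manifold is \emph{(Gromov) elliptic} if one spray dominates at every point \cite{Gromov}, and \emph{subelliptic} if a finite family does \cite{F02}.
Either condition implies the Oka property \cite{Gromov,F02}, and Stein Oka manifolds are elliptic \cite{Gromov}.
In general there are Oka manifolds which are not elliptic \cite{K20}.

Kusakabe \cite[Theorem~1.2]{K26} recently proved that an elliptic domain $\Omega$ is \emph{meromorphically pseudoconvex}: near each boundary point it becomes Stein once certain polar sets of meromorphic functions on it are taken out.
He deduced that a domain in a Stein manifold with $\Omega=\operatorname{int}\overline\Omega$ is elliptic if and only if it is Oka and Stein.
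His condition does not restrict thin parts of the boundary that lie in a hypersurface.
It holds, for example, for the complement in $\C^2$ of any closed subset of a complex line.
Our main theorem describes the boundary completely.

\begin{theorem}
	\label{theorem:main}
	Let $\Omega$ be a Gromov elliptic domain in a complex manifold $Y$.
	Then $\Omega=\Omega^*\setminus A$, where $\Omega^*\subset Y$ is a pseudoconvex domain and $A$ is a closed analytic subset of $\Omega^*$ of codimension at least two.
\end{theorem}

To recover meromorphic pseudoconvexity, work in a Stein open set $\Omega^*\cap V$ and remove the poles of $1/f$, where $f$ is holomorphic there, vanishes on $A$, and vanishes identically on no component.
The set $A$ is needed, because complements of algebraic sets of codimension at least two in $\C^n$ are elliptic \cite{Gromov}.
In a Stein manifold, Theorem~\ref{theorem:main} accounts for the whole difference between ellipticity and the Oka property, with no assumption on the boundary.

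\begin{theorem}
	\label{theorem:equivalence}
	For a domain $\Omega$ in a Stein manifold, the following are equivalent:
	\begin{enumerate}
		\item $\Omega$ is Gromov elliptic;
		\item $\Omega$ is Oka and is the complement of a closed analytic subset in a Stein domain;
		\item $\Omega$ has a dominating spray defined on a trivial bundle.
	\end{enumerate}
\end{theorem}

Kusakabe and Matsumura \cite[Theorem~1.1]{KM} proved that Oka manifolds are elliptic if they are weakly $1$-complete and carry a positive line bundle.
This does not cover the implication (2)$\Rightarrow$(3), since deleting a nonempty analytic set of codimension at least two from a Stein manifold destroys weak $1$-completeness.
They also found compact K\"ahler Oka manifolds which are not elliptic \cite[Theorem~1.2]{KM}, so Theorem~\ref{theorem:main} has no converse for Oka domains in a general manifold $Y$.

\begin{corollary}
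	\label{corollary:applications}
	\leavevmode
	\begin{enumerate}
		\item Every Gromov elliptic domain in a Stein manifold has a complete K\"ahler metric.
		\item If $Y$ is a Stein manifold of dimension $n\geq2$, $K\subset Y$ is compact, and $Y\setminus K$ is an elliptic domain, then $K$ is finite.
		For $Y=\C^n$ the converse holds.
		\item A domain in $\Pj^n$ is Gromov elliptic if and only if it is Oka and has the form described in Theorem~\ref{theorem:main}.
	\end{enumerate}
\end{corollary}

Part (1) solves \cite[Problem~1.4]{K26}.
In the situation of (2), Andrist, Shcherbina and Wold \cite[Theorem~1.1]{ASW} showed for $n\geq3$ that $K$ has only finitely many accumulation points, and \cite[Corollary~1.5]{K26} excludes nonempty sets $K=\overline{\operatorname{int}K}$ in $\C^n$ for $n\geq2$.
By (2), even the complement of a convergent sequence together with its limit in $\C^2$ is a nonelliptic Oka manifold.

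In Theorem~\ref{theorem:main}, ellipticity cannot be weakened to subellipticity.

\begin{theorem}
	\label{theorem:example}
	Let $n\geq3$ and
	\[
		K=\{(0,0,z):z\in\C\}\cup\{(1/k,0,0):k\in\mathbb Z\setminus\{0\}\}\subset\C^3.
	\]
	The domain $(\C^3\setminus K)\times\C^{n-3}$ is subelliptic but not Gromov elliptic.
	It is meromorphically pseudoconvex and has a complete K\"ahler metric.
\end{theorem}

As far as we know, this is the first subelliptic manifold shown to be nonelliptic.
For algebraic sprays the two notions coincide, by a theorem of Kaliman and Zaidenberg \cite{KZ}.
We do not settle whether a similar example exists in dimension two.

A weaker form of Theorem~\ref{theorem:main} does hold for subelliptic domains.
Call a subset of a complex manifold \emph{thin} if it is covered by countably many sets, each of which is a nowhere dense analytic subset of some open set.

\begin{theorem}
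	\label{theorem:subelliptic}
	Let $\Omega$ be a domain in a complex manifold $Y$, and suppose that a family of sprays on $\Omega$ dominates at some point.
	Then, for every coordinate ball $U\subset Y$, the set $\Omega\cap U$ is the complement of a closed thin set in a Stein open subset of $U$.
	In particular, $\Omega$ is pseudoconvex if $\Omega=\operatorname{int}\overline\Omega$, and the domains $\C^n\setminus\overline{\B^n}$ and $\C^n\setminus\mathbb R^n$ are not subelliptic for $n\geq2$.
\end{theorem}

For $n\geq3$, the statement about the ball is contained in \cite[Theorem~1.1]{ASW}.

Here is a sketch of the proof of Theorem~\ref{theorem:main}.
Let $D$ be a component of the intersection of $\Omega$ with a coordinate ball, and let $X$ be its envelope of holomorphy.
We start from two ideas of \cite{K26}, which builds on \cite{KM}.
The Taylor coefficients of the spray are polynomial functions on the affine bundle of splittings of its differential, and they must blow up at the boundary of $D$.
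Although the bundle need not extend to $X$, the algebraic relations among the coefficients do (Section~\ref{section:model}).
This confines $X\setminus D$ to a proper analytic set, essentially as in \cite{K26}.

The new step (Section~\ref{section:main}) treats an arbitrary irreducible analytic set $S$ which meets $D$.
We expand all the coefficients in power series along a family of arcs issuing from $S\cap D$, and arrange that these infinitely many series are defined over one finitely generated algebra over the functions on $S$.
They can then be specialized to every point $p$ of a Zariski open subset of $S$.
The specialized series keep the Taylor coefficients bounded along an approach to $p$, which forces $p\in D$.
Hence the smallest analytic set containing $X\setminus D$ has no component that meets $D$.
Sections~\ref{section:converse} and~\ref{section:subelliptic} prove the remaining results.

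\section{Preliminaries}
\label{section:preliminaries}

Domains are connected.
A domain is \emph{pseudoconvex} if its intersection with a suitable neighborhood of each boundary point is Stein.
A \emph{coordinate ball} is an open set identified with $\B^n$ by a holomorphic chart.
Hypersurfaces are closed analytic sets of pure codimension one, possibly empty.

We consider countable families $(f_\alpha)$ of functions in which every index $\alpha$ has an integer \emph{weight} $m_\alpha\geq1$.
A family of holomorphic functions is \emph{exponentially bounded} if for every compact set there is a constant $C$ such that $|f_\alpha|\leq C^{m_\alpha}$ on that set for all $\alpha$.

\subsection{Envelopes of holomorphy}
The envelope of holomorphy $\widehat N$ of a domain $N\subset\C^k$ is a connected Stein manifold with a locally biholomorphic map to $\C^k$.
It contains $N$ as an open subset, and $\cO(\widehat N)=\cO(N)$.
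The envelope of $N\times\C^l$ is $\widehat N\times\C^l$.
We use three further facts.
\begin{enumerate}[label=\upshape(E\arabic*)]
	\item Every meromorphic function on $N$ extends meromorphically to $\widehat N$, and so is a quotient of two elements of $\cO(\widehat N)$ \cite{KS}.
	\item For every compact $L\subset\widehat N$ there is a compact $L_0\subset N$ with $\sup_L|f|\leq\sup_{L_0}|f|$ for all $f\in\cO(\widehat N)$.
	(Use the open mapping theorem and pass to powers of $f$.)
	\item For every hypersurface $P$ of $N$ there is a hypersurface $\widehat P$ of $\widehat N$ with $\widehat P\cap N\subset P$ such that $\widehat N\setminus\widehat P$ is the envelope of holomorphy of $N\setminus P$.
	This is Dloussky's theorem \cite{Dloussky}; see \cite[Theorem~3.4.8]{JP}.
\end{enumerate}

\begin{lemma}
	\label{lemma:poles}
	Let $(f_\alpha)$ be a family of meromorphic functions on $\widehat N$.
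	Suppose that every point of $N$ has a neighborhood in which the family is holomorphic and exponentially bounded outside a nowhere dense analytic set.
	Then the union $P$ of the polar sets of the $f_\alpha$ is a hypersurface of $\widehat N$, and the family is exponentially bounded on $\widehat N\setminus P$.
\end{lemma}

\begin{proof}
	If a holomorphic family is exponentially bounded outside a nowhere dense analytic set $T$, then it is exponentially bounded across $T$.
	Indeed, each point of $T$ is the center of a small affine disc whose boundary misses $T$, and the maximum principle applies to nearby translates of this disc.

	Locally in $N$, the set $P$ is a union of irreducible components of codimension one of an analytic set.
	So $P\cap N$ is a hypersurface, and the family is exponentially bounded on $N\setminus P$.
	By (E3) and (E2), it is holomorphic and exponentially bounded outside a hypersurface $\widehat P$ of $\widehat N$.
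	Hence $P$ is a union of irreducible components of $\widehat P$, and the first paragraph gives the bounds on $\widehat N\setminus P$.
\end{proof}

\subsection{Specialization and lifting}
The first lemma is \cite[Proposition~5.23]{AM}.

\begin{lemma}
	\label{lemma:specialization}
	Let $\cB\subset\cC$ be integral domains, with $\cC$ finitely generated as a $\cB$-algebra, and let $0\neq c\in\cC$.
	There is $0\neq b\in\cB$ such that every homomorphism $\cB\to\C$ which does not kill $b$ extends to a homomorphism $\cC\to\C$ which does not kill $c$.
\end{lemma}

The second is a case of Tougeron's implicit function theorem \cite{Tougeron}.

\begin{lemma}
	\label{lemma:lifting}
	Let $f(y,\tau)$ be a holomorphic germ at the origin with values in $\C^r$, where $\tau\in\C^r$, and let $t$ be one of the coordinates $y$.
	Suppose that $\det\partial_\tau f(y,0)$ divides $t^k$ and that $t^{2k+1}$ divides $f(y,0)$.
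	Then there is a holomorphic germ $\tau(y)$, divisible by $t^{k+1}$, with $f(y,\tau(y))=0$.
\end{lemma}

\begin{proof}
	Choose a holomorphic matrix $J(y)$ with $\partial_\tau f(y,0)J(y)=t^k\id$.
	Then $t^{-2k}f(y,t^kJv)$ is holomorphic and equals $t^{-2k}f(y,0)+v+O(|v|^2)$.
	By the implicit function theorem it has a zero $v(y)$, which vanishes on $\{t=0\}$ by uniqueness.
	Put $\tau=t^kJv$.
\end{proof}

\subsection{Taylor coefficients of a dominating spray}
\label{subsection:Taylor}
A \emph{polynomial function} on a holomorphic affine bundle is a holomorphic function whose restrictions to the fibers are polynomials of bounded degree.

Let $s:E\to\Omega$ be a dominating spray on a domain $\Omega\subset Y$, let $U\subset Y$ be a coordinate ball, and let $D$ be a component of $\Omega\cap U$.
Write $\pi:X\to\C^n$ for the envelope of holomorphy of $D$; then $\pi(X)\subset U$.
Following \cite{K26}, let $W\to D$ be the affine bundle whose fiber $W_x$ consists of the linear maps $\sigma:\C^n\to E_x$ with $ds_{0_x}\circ\sigma=\id$.
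For $\sigma\in W_x$ and small $\xi$ we have an expansion
\[
	s(\sigma\xi)=x+\xi+\sum_{|\gamma|\geq2}A_\gamma(\sigma)\xi^\gamma .
\]
Let $(a_\alpha)$ be the family of all components of all $A_\gamma$, a component of $A_\gamma$ having weight $|\gamma|$.
The terms of degree $m$ in $\xi$ come from the homogeneous term of degree $m$ of $s|_{E_x}$, so each $a_\alpha$ is a polynomial function on $W$.
By Cauchy's estimates, the family is exponentially bounded.
The next lemma is a qualitative version of \cite[Lemma~2.2]{K26}.

\begin{lemma}
	\label{lemma:barrier}
	If $\sigma_j\in W_{x_j}$, $x_j\to p$ in $X$, and $|a_\alpha(\sigma_j)|\leq C^{m_\alpha}$ for all $j$ and $\alpha$, then $p\in D$.
\end{lemma}

\begin{proof}
	Put $y=\pi(p)\in U$, and let $S_j(\xi)$ be the power series above for $\sigma_j$.
	For small $\epsilon>0$, all $S_j$ converge near the ball $\{|\xi|\leq\epsilon\}$ and satisfy $|S_j(\xi)-x_j-\xi|\leq\epsilon/2$ on it.
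	If $\epsilon$ is small and $j$ is large, $S_j$ takes values in $U$.
	It then coincides with $s(\sigma_j\,\cdot)$ on the ball and maps it into $D$.
	When $|x_j-y|\leq\epsilon/2$, the map $\xi\mapsto\xi-S_j(\xi)+y$ sends the ball to itself, and a fixed point gives $y\in D$.
	Thus $x_j\to y$ in $D$, and $p=y$.
\end{proof}

\section{An algebraic model over the envelope}
\label{section:model}

In this section $D\subset\C^n$ is any domain, $\pi:X\to\C^n$ is its envelope of holomorphy, $W\to D$ is a holomorphic affine bundle, and $(a_\alpha)$ is an exponentially bounded family of polynomial functions on $W$.
Fix a domain $X'\Subset X$ which meets $D$, and put $R=\cO(X')$.
A \emph{trivializing ball} is a ball $V\subset D$ with an affine trivialization $W|_V\cong V\times\C^\nu$, whose fiber coordinates we call $\tau$.
Polynomial functions on $W$ then become elements of $\cO(V)[\tau]$.

\begin{proposition}
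	\label{proposition:model}
	There are polynomial functions $F=(F_1,\dots,F_r)$ and $G$ on $W$, a polynomial $Q\in\cO(X)[\zeta_1,\dots,\zeta_r,\omega]$ monic in $\omega$, and a nonzero multiple $h\in\cO(X)[\zeta]$ of the discriminant of $Q$ in $\omega$, such that the following hold for
	\[
		Z=\{(x,\zeta,\omega)\in X'\times\C^r\times\C: Q(x,\zeta,\omega)=0,\ h(x,\zeta)\neq0\}.
	\]
	\begin{enumerate}
		\item We have $Q(x,F,G)=0$ on $W$, and $F_1,\dots,F_r$ are algebraically independent over $\cO(V)$ for every trivializing ball $V$.
		\item There are integers $k_\alpha\geq0$ and polynomials $P_\alpha\in R[\zeta,\omega]$ with
		\[
			h(x,F)^{k_\alpha}a_\alpha=P_\alpha(x,F,G)\quad\text{over }D\cap X',
		\]
		and the functions $\widehat a_\alpha=P_\alpha/h^{k_\alpha}$ are exponentially bounded on $Z$.
		\item There is a thin set $\Sigma\subset D\times\C^r$ such that every point of $Z$ lying over $(D\times\C^r)\setminus\Sigma$ equals $(x,F(w),G(w))$ for some $w\in W_x$.
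		At such a point, $\widehat a_\alpha=a_\alpha(w)$ for all $\alpha$.
	\end{enumerate}
\end{proposition}

Note that $Z$ is an unramified finite covering of $\{h\neq0\}\subset X'\times\C^r$.

\begin{proof}
	\emph{Step~1: Linear disjointness.}
	Let $M$ be the fraction field of $\cO(X)$.
	By (E1) it is the field of all meromorphic functions on $D$.
	Let $\cP$ be the ring of polynomial functions on $W$, let $V$ be a trivializing ball, and let $M_V$ be the field of meromorphic functions on $V$, so that $\cP\subset M_V[\tau]$.

	Consider a minimal family $f_1,\dots,f_k\in\cP$ which is linearly dependent over $M_V$, and write $f_k=\sum_{i<k}c_if_i$ with $c_i\in M_V$.
	The $f_i$ are sections of one holomorphic vector bundle on $D$, namely that of fiberwise polynomials of a sufficiently large degree.
	By the identity theorem, $f_1\wedge\dots\wedge f_k\equiv0$ on $D$, whereas $f_1\wedge\dots\wedge f_{k-1}\not\equiv0$.
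	Cramer's rule therefore extends the $c_i$ to meromorphic functions on $D$, so $c_i\in M$.
	This shows that the fraction field of $\cP$ and $M_V$ are linearly disjoint over $M$ inside $M_V(\tau)$.

	\emph{Step~2: The polynomial $Q$.}
	Let $L$ be the field generated over $M$ by all the $a_\alpha$.
	By Step~1, elements of $L$ which are algebraically independent over $M$ remain so over $M_V$.
	Hence $L$ has a finite transcendence basis $F_1,\dots,F_r$, which we choose among the $a_\alpha$.
	Moreover, $L$ and $M_V(F)$ are linearly disjoint over $M(F)$.
	Their compositum is algebraic over $M_V(F)$ and lies in the finitely generated extension $M_V(\tau)$, so it is finite over $M_V(F)$.
	Thus $d=[L:M(F)]$ is finite.

	Some linear combination of the $a_\alpha$ generates $L$ over $M(F)$.
	Multiplying it by a suitable nonzero element of $\cO(X)[F]$, we obtain a generator $G\in\cP$ whose minimal polynomial is $Q(x,F,\omega)$ with $Q\in\cO(X)[\zeta,\omega]$ monic of degree $d$ in $\omega$.
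	By linear disjointness, this is also its minimal polynomial over $M_V(F)$, for every $V$.
	This gives (1).
	Write
	\begin{equation}
		\label{equation:expansion}
		a_\alpha=\sum_{i=0}^{d-1}b_{\alpha i}(x,F)\,G^i,\qquad b_{\alpha i}\in M(\zeta),
	\end{equation}
	and give $b_{\alpha i}$ the weight $m_\alpha$.

	\emph{Step~3: Bounds over $D$.}
	By the Jacobian criterion, some $r\times r$ minor $\delta\in\cO(V)[\tau]$ of $\partial F/\partial\tau$ is nonzero; if $r=0$ we take $\delta=1$.
	Apply Lemma~\ref{lemma:specialization} to
	\[
		\cO(V)[\zeta,\omega]/(Q)\cong\cO(V)[F,G]\subset\cO(V)[\tau]
	\]
	and to $c=\delta$.
	Let $g\in\cO(V)[\zeta]$ be the product of the discriminant of $Q$ and the norm over $\cO(V)[\zeta]$ of the resulting element $b$.
	Then $g\neq0$, and $b$ divides $g$.

	Suppose that $g(x,\zeta)\neq0$.
	The polynomial $Q(x,\zeta,\cdot)$ has $d$ distinct roots.
	For each root $\omega$, evaluation at $(x,\zeta,\omega)$ extends to a homomorphism $\cO(V)[\tau]\to\C$ which does not kill $\delta$.
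	This homomorphism is evaluation at a point $w\in W_x$ with $F(w)=\zeta$, $G(w)=\omega$ and $\delta(w)\neq0$.
	Let $\Sigma$ be the union of the sets $\{g=0\}$ for countably many trivializing balls covering $D$.
	This proves the first assertion of (3), and the second will follow from (2).

	By the implicit function theorem, near such a point $(x,\zeta)$ there are holomorphic sections $w_1,\dots,w_d$ of the map $W\to D\times\C^r$ given by the projection and $F$, with $G(w_1),\dots,G(w_d)$ pairwise distinct.
	Substituting them in \eqref{equation:expansion} and inverting the Vandermonde matrix, we see that the $b_{\alpha i}$ are holomorphic and exponentially bounded on $\{g\neq0\}\subset V\times\C^r$.

	\emph{Step~4: One denominator.}
	By Step~3, Lemma~\ref{lemma:poles} applies to the functions $b_{\alpha i}(x,\zeta/\zeta_0)$ on $X\times\C^{r+1}$, the envelope of $D\times\C^{r+1}$.
	The union $P$ of their polar sets is thus a hypersurface.
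	It is invariant under scaling of $(\zeta_0,\zeta)$, and so are its irreducible components.
	A component which meets $X'\times\C^{r+1}$ therefore meets the compact set $\overline{X'}\times\{0\}$.
	So there are only finitely many such components, and each lies in the polar set of some $b_{\alpha i}(x,\zeta/\zeta_0)$.
	Let $h\in\cO(X)[\zeta]$ be the product of the discriminant of $Q$ and of denominators of these finitely many $b_{\alpha i}$.

	Setting $\zeta_0=1$, we find that all $b_{\alpha i}$ are holomorphic and exponentially bounded on $\{h\neq0\}\subset X'\times\C^r$.
	The polar divisor of each $b_{\alpha i}$ has only finitely many components meeting $X'\times\C^r$, so $h^{k_\alpha}b_{\alpha i}$ is holomorphic there for large $k_\alpha$.
	Being rational in $\zeta$, it belongs to $R[\zeta]$.
	Now (2) holds with $P_\alpha=\sum_ih^{k_\alpha}b_{\alpha i}\,\omega^i$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:main}}
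\label{section:main}

We keep the setting of Section~\ref{section:model}.

\begin{proposition}
	\label{proposition:analytic}
	Assume the following condition:
	\begin{enumerate}[label=\upshape($*$)]
		\item if $w_j\in W_{x_j}$, $x_j\to p$ in $X$, and $|a_\alpha(w_j)|\leq C^{m_\alpha}$ for all $j$ and $\alpha$, then $p\in D$.
	\end{enumerate}
	Then $X\setminus D$ is a nowhere dense analytic subset of $X$.
\end{proposition}

\begin{proof}
	The domains $X'$ exhaust $X$, so it suffices to treat $K=X'\setminus D$.
	We use the data of Proposition~\ref{proposition:model}.

	\emph{Step~1: Density of $D$.}
	Let $T=\{x\in X':h(x,\cdot)\equiv0\}$, a proper analytic subset of $X'$.
	If $p\in X'\setminus T$ lies in the closure of $D$, then $Z$ has a point over $p$, and this point is a limit of points of $Z$ over $(D\times\C^r)\setminus\Sigma$.
	By Proposition~\ref{proposition:model}\,(2),\,(3) and $(*)$, we get $p\in D$.
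	Since $X'\setminus T$ is connected and meets $D$, it is contained in $D$.
	Thus $K\subset T$, and $(D\times\C^r)\setminus\Sigma$ meets every nonempty open subset of $X'\times\C^r$.

	Let $K'$ be the smallest analytic subset of $X'$ containing $K$, and suppose that $K'\neq K$.
	Then some irreducible component $S$ of $K'$ meets $D$.
	We shall find $b\in R$ with
	\begin{equation}
		\label{equation:goal}
		b|_S\not\equiv0\qquad\text{and}\qquad S\setminus\{b=0\}\subset D.
	\end{equation}
	Replacing $S$ by $S\cap\{b=0\}$ then contradicts the minimality of $K'$.

	\emph{Step~2: A family of arcs.}
	Choose a regular point $q_0$ of $S$ in $D$, a trivializing ball $V\subset D\cap X'$ around it, and a nonzero $r\times r$ minor $\delta$ of $\partial F/\partial\tau$.
	By Proposition~\ref{proposition:model}\,(1), the element
	\[
		H(x,\tau)=\delta(x,\tau)\,h(x,F(x,\tau))\in\cO(V)[\tau]
	\]
	is nonzero.
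	After a translation in $\tau$ we have $H(\cdot,0)\not\equiv0$.
	Choose $e\in\C^n$ with $H(q_0+te,0)\not\equiv0$ in $t$.
	Let $t^k$ be the highest power of $t$ dividing $H(q+te,0)$ as a function of $(q,t)\in S\times\C$ near $(q_0,0)$.
	Moving $q_0$ slightly within $S$, we may assume that the quotient does not vanish at $(q_0,0)$.

	Put $\ell=2k+1$ and $\cO_0=\cO_{S,q_0}$.
	Let $\Lambda$ be the ring of holomorphic germs in $(q,t,u)\in S\times\C\times\C^{n+r}$ at $(q_0,0,0)$, and write $u=(u',u'')\in\C^n\times\C^r$.
	Let $\zeta^\circ\in\cO_0[t]^r$ be the Taylor polynomial in $t$ of $F(q+te,0)$ of degree less than $\ell$, and define
	\[
		\tilde x=q+te+t^\ell u',\qquad \tilde\zeta=\zeta^\circ+t^\ell u''.
	\]
	Then $F(\tilde x,0)\equiv\tilde\zeta$ modulo $t^\ell$.
	Also $H(\tilde x,0)$ is $t^k$ times a unit of $\Lambda$, so $\delta(\tilde x,0)$ divides $t^k$.
	Apply Lemma~\ref{lemma:lifting} in the $r$ variables belonging to the minor $\delta$, keeping the others zero.
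	We obtain $\tilde\tau\in t^{k+1}\Lambda^\nu$ with $F(\tilde x,\tilde\tau)=\tilde\zeta$.
	Put
	\[
		\tilde\omega=G(\tilde x,\tilde\tau),\qquad\tilde a_\alpha=a_\alpha(\tilde x,\tilde\tau).
	\]
	These elements of $\Lambda$ satisfy
	\begin{equation}
		\label{equation:relations}
		Q(\tilde x,\tilde\zeta,\tilde\omega)=0,\qquad
		h(\tilde x,\tilde\zeta)^{k_\alpha}\,\tilde a_\alpha=P_\alpha(\tilde x,\tilde\zeta,\tilde\omega).
	\end{equation}
	Since $H(\tilde x,\tilde\tau)\equiv H(\tilde x,0)$ modulo $t^{k+1}$, the germ $h(\tilde x,\tilde\zeta)$ divides $t^k$.
	So does $\partial_\omega Q(\tilde x,\tilde\zeta,\tilde\omega)$, because the discriminant of $Q$ lies in the ideal $(Q,\partial_\omega Q)$.
	Hence
	\begin{equation}
		\label{equation:units}
		h(\tilde x,\tilde\zeta)=t^i\varepsilon_1,\qquad
		\partial_\omega Q(\tilde x,\tilde\zeta,\tilde\omega)=t^j\varepsilon_2,
	\end{equation}
	where $0\leq i,j\leq k$ and $\varepsilon_1,\varepsilon_2$ are units of $\Lambda$.

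	\emph{Step~3: Finite generation.}
	Regard $\Lambda$ as a subring of $\cO_0[[t,u]]$.
	Let $\cB\subset\cO_0$ be the image of $R$.
	The partial derivatives with respect to the coordinates $\pi$ preserve $R$, so Taylor's formula gives $f(\tilde x)\in\cB[[t,u]]$ for all $f\in R$.

	Modulo $t^{k+1}$, the series $\tilde\omega$ equals $G(q+te,0)$ and does not depend on $u$.
	If $\omega^\circ\in\cO_0[t]$ is the Taylor polynomial of $\tilde\omega|_{u=0}$ of degree at most $k+1$, we therefore have
	\[
		\tilde\omega=\omega^\circ+t^{k+1}\upsilon,
	\]
	where $\upsilon\in\cO_0[[t,u]]$ has constant term zero.
	Let $\cC\subset\cO_0$ be the $\cB$-algebra generated by the coefficients of $\zeta^\circ$ and $\omega^\circ$, the constant terms of $\varepsilon_1$ and $\varepsilon_2$, and the inverses of these two constant terms.
	It is a finitely generated $\cB$-algebra and an integral domain.
	We claim that
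	\begin{equation}
		\label{equation:finite}
		\tilde\omega\in\cC[[t,u]]\qquad\text{and}\qquad\tilde a_\alpha\in\cC[[t,u]]\quad\text{for every }\alpha.
	\end{equation}

	With a new variable $v$, consider the following polynomial over $\cC[[t,u]]$:
	\[
		Q(\tilde x,\tilde\zeta,\omega^\circ+t^{k+1}v)
		=Q(\tilde x,\tilde\zeta,\omega^\circ)+t^{k+1}\partial_\omega Q(\tilde x,\tilde\zeta,\omega^\circ)\,v+t^{2k+2}v^2(\cdots).
	\]
	As $j\leq k$, \eqref{equation:units} shows that $\partial_\omega Q(\tilde x,\tilde\zeta,\omega^\circ)$ is $t^j$ times a series with the same constant term as $\varepsilon_2$.
	Putting $v=\upsilon$, we see that the first term is divisible by $t^{k+1+j}$.
	Thus
	\[
		Q_1(t,u,v)=t^{-k-1-j}\,Q(\tilde x,\tilde\zeta,\omega^\circ+t^{k+1}v)\in\cC[[t,u]][v].
	\]
	We have $Q_1(t,u,\upsilon)=0$, so $Q_1(0,0,0)=0$, and $\partial_vQ_1(0,0,0)$ is a unit of $\cC$.
	By the formal implicit function theorem, $Q_1$ has a root with constant term zero in $\cC[[t,u]]$, and only one such root in $\cO_0[[t,u]]$.
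	Hence $\upsilon$ and $\tilde\omega$ lie in $\cC[[t,u]]$.
	By \eqref{equation:units} and the definition of $\cC$, the series $\varepsilon_1$ is a unit of $\cC[[t,u]]$.
	Now \eqref{equation:relations} gives $t^{ik_\alpha}\tilde a_\alpha\in\cC[[t,u]]$, which proves \eqref{equation:finite}.

	\emph{Step~4: Specialization.}
	Since $S$ is irreducible, $\cB$ is the ring of restrictions to $S$ of the elements of $R$, and evaluation at any $p\in S$ is a homomorphism $\cB\to\C$.
	Lemma~\ref{lemma:specialization} gives $b\in R$ with $b|_S\not\equiv0$ such that, whenever $p\in S$ and $b(p)\neq0$, this homomorphism extends to $\varphi:\cC\to\C$.
	Fix such $p$ and $\varphi$, and apply $\varphi$ to power series coefficientwise.
	Using $\pi$ as a chart at $p$, put
	\[
		x_p=p+te+t^\ell u',\qquad
		\zeta_p=\varphi(\zeta^\circ)+t^\ell u'',\qquad
		\omega_p=\varphi(\tilde\omega).
	\]
	For $f\in R$, the series $\varphi(f(\tilde x))$ is the Taylor series of $f(x_p)$.
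	In particular, $\varphi(Q_1)$ has convergent coefficients, and its derivative in $v$ at the origin is nonzero.
	The holomorphic implicit function theorem shows that $\varphi(\upsilon)$ converges, and hence so does $\omega_p$.

	By \eqref{equation:relations} and \eqref{equation:units}, the holomorphic germ $\beta=(x_p,\zeta_p,\omega_p)$ satisfies $Q\circ\beta=0$, and $h(x_p,\zeta_p)$ is $t^i$ times a nonvanishing germ.
	Choose $\epsilon>0$ such that $\beta$ is holomorphic and $t^{-i}h(x_p,\zeta_p)$ is zero-free near
	\[
		\Delta=\{|t|\leq\epsilon,\ |u|\leq\epsilon\}.
	\]
	Then $\beta$ maps $\Delta\setminus\{t=0\}$ into $Z$.
	By \eqref{equation:relations} and \eqref{equation:finite}, the Taylor series of $P_\alpha\circ\beta$ is $t^{ik_\alpha}\varphi(\varepsilon_1^{k_\alpha}\tilde a_\alpha)$, which is divisible by $t^{ik_\alpha}$.
	So every function $\widehat a_\alpha\circ\beta$ extends holomorphically across $\{t=0\}$ to all of $\Delta$.
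	The set $\beta(\Delta\cap\{|t|=\epsilon\})$ is compact in $Z$.
	Proposition~\ref{proposition:model}\,(2) and the maximum principle in $t$ give a constant $C$ with
	\[
		|\widehat a_\alpha\circ\beta|\leq C^{m_\alpha}\quad\text{on }\Delta\text{ for all }\alpha.
	\]

	For fixed $t\neq0$, the map $u\mapsto(x_p,\zeta_p)$ is open.
	By Step~1, it takes a value in $(D\times\C^r)\setminus\Sigma$ for some $|u|<\epsilon$.
	Letting $t\to0$ and using Proposition~\ref{proposition:model}\,(3), we obtain a sequence in $W$ whose base points tend to $p$ and on which $|a_\alpha|\leq C^{m_\alpha}$ for all $\alpha$.
	Condition $(*)$ gives $p\in D$.
	This proves \eqref{equation:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
	Let $U$, $D$, $X$, $W$ and $(a_\alpha)$ be as in Section~\ref{subsection:Taylor}.
	By Lemma~\ref{lemma:barrier} and Proposition~\ref{proposition:analytic}, $X\setminus D$ is a nowhere dense analytic set.
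	It contains no nonempty hypersurface $T$ of $X$, for $X\setminus T$ would be Stein, and some holomorphic function on $D$ would fail to extend to $X$.
	The local homeomorphism $\pi$ is injective on the dense open set $D$, and hence on $X$.
	Thus $D^*=\pi(X)\subset U$ is a Stein domain in which the complement of $D$ is analytic of codimension at least two.
	Since $D$ is dense in $D^*$, no other component of $\Omega\cap U$ meets $D^*$.

	Let $\Omega^*$ be the union of all open sets $N\subset Y$ for which $N\setminus\Omega$ is an analytic subset of $N$ of codimension at least two.
	Then $\Omega^*$ is a domain, and $A=\Omega^*\setminus\Omega$ is a closed analytic subset of it of codimension at least two.
	Let $N$ be a component of $\Omega^*\cap U$.
	The set $D=N\setminus A$ is connected, so it is a component of $\Omega\cap U$, and $D^*\subset N$ by the first paragraph.
	Riemann's second extension theorem extends every holomorphic function on $D^*$ to $N$.
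	As $D^*$ is Stein, $N=D^*$.
	Therefore $\Omega^*\cap U$ is Stein for every coordinate ball $U$.
\end{proof}

\section{Sprays on Zariski open subsets of Stein manifolds}
\label{section:converse}

We use Forstneri\v c's Oka principle in the following form \cite[Theorem~1.1(C)]{F10}.
Let $\cZ\to N$ be a holomorphic submersion onto a Stein manifold which, for some stratification of $N$ by closed analytic subsets, is a holomorphic fiber bundle with Oka fiber over each stratum.
If a continuous section is holomorphic near a closed analytic subset of $N$, then there is a global holomorphic section with the same $1$-jet along that subset.

For $A=\emptyset$, the next proposition is due to Gromov \cite{Gromov}.
Oka principles for maps with a prescribed preimage of a subvariety appear in \cite[Theorem~6.1]{F02}, and the proof is in the same spirit.

\begin{proposition}
	\label{proposition:converse}
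	Let $X$ be a connected Stein manifold and $A\subsetneq X$ a closed analytic subset.
	If $\Omega=X\setminus A$ is Oka, then it has a dominating spray $\Omega\times\C^N\to\Omega$ for some $N$.
\end{proposition}

\begin{proof}
	Put $n=\dim X$.
	Embed $X$ as a closed submanifold of some $\C^l$, and choose linear projections $\rho_x:\C^l\to T_xX$ depending holomorphically on $x\in X$.
	The map
	\[
		\lambda(x,y)=\rho_x(y-x)\in T_xX\qquad(x,y\in X)
	\]
	vanishes on the diagonal, where its derivative in $y$ is the identity.
	Choose finitely many holomorphic functions $f=(f_i)$ on $X$ whose common zero set is $A$, and finitely many holomorphic vector fields $V_j$ spanning $TX$.
	Define $\Phi_x:\C^N\to T_xX$ by
	\[
		\Phi_x(u)=\sum_{i,j}u_{ij}\,f_i(x)^2\,V_j(x).
	\]
	This map is surjective for $x\in\Omega$ and zero for $x\in A$.
	Put
	\begin{align*}
		\cZ_0&=\{(x,y,u)\in X\times X\times\C^N:\lambda(x,y)=\Phi_x(u)\},\\
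		\cZ&=\{(x,y,u)\in\cZ_0:x,y\in\Omega\}\cup\{(x,x,u):x\in A,\ u\in\C^N\}.
	\end{align*}

	We check that $\cZ$ is open in $\cZ_0$ and that its projection to the first factor is a submersion.
	Near a point $(x_0,x_0,u_0)$ with $x_0\in A$, the implicit function theorem represents $\cZ_0$ as the graph of a holomorphic map $y(x,u)$, and $|y(x,u)-x|\leq C|f(x)|^2$.
	Hence $y(x,u)=x$ for $x\in A$.
	For $x\in\Omega$ near $x_0$ we get $|f(y(x,u))-f(x)|\leq C'|f(x)|^2<|f(x)|$, so $y(x,u)\in\Omega$.
	Thus the graph lies in $\cZ$.
	Over a small open set $V\subset\Omega$, a holomorphic splitting of $\Phi$ gives $\cZ|_V\cong V\times\Omega\times\C^{N-n}$.
	This proves both assertions.
	Moreover, $\cZ$ is a fiber bundle over $\Omega$ with Oka fiber $\Omega\times\C^{N-n}$, and $\cZ|_A=A\times\C^N$.
	The Oka principle therefore applies to the pullback of $\cZ$ to $X\times\C^N$.

	For $(x,t)$ near $X\times\{0\}$, let $y(x,t)$ be the solution near $x$ of $\lambda(x,y)=\Phi_x(t)$.
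	Since $(x,x,0)\in\cZ$ and $\cZ$ is open in $\cZ_0$, the map $(x,t)\mapsto(x,y(x,t),t)$ is a holomorphic section of the pullback near $X\times\{0\}$.
	It satisfies $y(x,0)=x$ and $\partial_ty(x,0)=\Phi_x$.
	Precompose it with the radial retraction onto $\{|t|\leq\epsilon(x)\}$, for a small positive continuous function $\epsilon$.
	This gives a global continuous section which is unchanged near $X\times\{0\}$.
	Let $s$ be the $y$-component of a holomorphic section with the same $1$-jet along $X\times\{0\}$.
	Then $s(\Omega\times\C^N)\subset\Omega$, $s(x,0)=x$, and $\partial_ts(x,0)=\Phi_x$ is surjective for $x\in\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:equivalence}]
	Assume (1).
	Then $\Omega$ is Oka \cite{Gromov}, and the domain $\Omega^*$ of Theorem~\ref{theorem:main} is Stein \cite{DG}, so (2) holds.
	Proposition~\ref{proposition:converse} gives (2)$\Rightarrow$(3), and (3) is a special case of (1).
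\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:applications}]
	(1) By Grauert's theorem \cite{Grauert}, the complement of a closed analytic set in a Stein manifold has a complete K\"ahler metric.
	Apply it to Theorem~\ref{theorem:equivalence}\,(2).

	(2) Let $\Omega=Y\setminus K$.
	By Hartogs's theorem, every holomorphic function on the Stein domain $\Omega^*\supset\Omega$ extends to $Y$, so $\Omega^*=Y$.
	Thus $K$ is a compact analytic subset of a Stein manifold, and it is finite.
	Complements of finite sets in $\C^n$ are elliptic \cite{Gromov}.

	(3) Necessity follows from Theorem~\ref{theorem:main}.
	Conversely, let $\Omega=\Omega^*\setminus A$ be Oka.
	If $\Omega^*\neq\Pj^n$, then $\Omega^*$ is Stein \cite{Takeuchi}, and Proposition~\ref{proposition:converse} applies.
	If $\Omega^*=\Pj^n$, then $A$ is algebraic of codimension at least two.
	In this case $\Omega$ is algebraically subelliptic \cite[Section~6.4]{F17}, and hence elliptic \cite[Theorem~1.1]{KZ}.
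\end{proof}

\section{Subelliptic domains}
\label{section:subelliptic}

\begin{proof}[Proof of Theorem~\ref{theorem:example}]
	We first show that $\Omega=\C^3\setminus K$ is subelliptic.
	In the coordinates $(x,y,z)$, the vector fields
	\[
		y\,\partial_x,\quad y\,\partial_y,\quad y\,\partial_z,\quad
		xz\,\partial_x,\quad xz\,\partial_y,\quad xz\,\partial_z
	\]
	are complete on $\C^3$ and vanish on $K$.
	Their flows are sprays on $\Omega$, which dominate wherever $y\neq0$ or $xz\neq0$.
	The remaining points of $\Omega$ are the points $(x,0,0)$ with $x\neq0$ and $1/x\notin\mathbb Z$.

	For these we use an explicit instance of Serre's construction of rank two bundles.
	Define a vector bundle $E$ on $\C^2\setminus\{0\}$ by gluing the trivial bundles of rank two over $\{x\neq0\}$ and $\{y\neq0\}$, the transition from the first chart to the second being
	\[
		(v_1,v_2)\longmapsto\bigl(yv_1+\sin(\pi/x)\,v_2,\ v_2\bigr)\qquad(xy\neq0).
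	\]
	The first coordinate in the second chart extends to a fiberwise linear function $\eta:E\to\C$, which is given in the first chart by $yv_1+\sin(\pi/x)v_2$.
	It vanishes on the whole fiber exactly over the points $(1/k,0)$, $k\in\mathbb Z\setminus\{0\}$.
	Pull $E$ back to $\Omega$ by the projection to $(x,y)$, and put
	\[
		s(v)=(x,\,y,\,z+\eta(v))\qquad(v\in E_{(x,y,z)}).
	\]
	If $(x,y)=(1/k,0)$, then $s(v)$ is the base point of $v$.
	Otherwise the whole line $\{(x,y)\}\times\C$ lies in $\Omega$.
	So $s$ is a spray on $\Omega$, and at each remaining point its differential has image $\C\,\partial_z$.

	The automorphisms $(x,y,z)\mapsto(e^zx,y,z)$ and $(x,y,z)\mapsto(x,y+xz,z)$ fix $\{xz=0\}\supset K$ pointwise.
	Conjugating $s$ by them gives two more sprays on $\Omega$, with directions $\partial_z+x\partial_x$ and $\partial_z+x\partial_y$ at the remaining points.
	Since $x\neq0$ there, these nine sprays dominate on $\Omega$.
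	Adding translations, we see that $\Omega_n=\Omega\times\C^{n-3}$ is subelliptic.

	The complement of $\Omega_n$ lies in the analytic set $\{y=xz=0\}$ of codimension two, so all holomorphic functions on $\Omega_n$ extend to $\C^n$.
	If $\Omega_n$ were elliptic, Theorem~\ref{theorem:main} would therefore give $\Omega_n^*=\C^n$, and $K$ would be analytic.
	But an analytic subset of $\C^3$ containing all the points $(1/k,0,0)$ contains the $x$-axis.
	Hence $\Omega_n$ is not elliptic.

	Removing the polar set of $1/y$ from $\Omega_n$ leaves the Stein manifold $\C^*\times\C^{n-1}$, so $\Omega_n$ is meromorphically pseudoconvex.
	Finally, $\C^n\setminus\Omega_n$ is a countable union of affine subspaces $A_k$.
	Take complete K\"ahler forms $\omega_k$ on $\C^n\setminus A_k$ \cite{Grauert}, and numbers $\epsilon_k>0$ such that $\sum_k\epsilon_k\omega_k$ converges in $\mathcal C^\infty(\Omega_n)$.
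	A path of finite length for this sum has a limit in every $\C^n\setminus A_k$, and hence in $\Omega_n$.
	So the sum is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:subelliptic}]
	Choose sprays $s_j:E_j\to\Omega$, $1\leq j\leq n$, with repetitions allowed, such that $ds_1(v_1),\dots,ds_n(v_n)$ are independent for some vectors $v_j\in E_j$ over one point.
	Let $D$ be a component of $\Omega\cap U$, with envelope $\pi:X\to U$.
	On $W=\bigoplus_jE_j|_D$ write
	\[
		s_j(\lambda v_j)=x+\sum_{m\geq1}\eta_{jm}(v_j)\,\lambda^m.
	\]
	The components of the $\eta_{jm}$, with weight $m$, form an exponentially bounded family of polynomial functions.
	Since $\Omega$ is connected, $\det(\eta_{11},\dots,\eta_{n1})\not\equiv0$ on $W$.

	Apply Proposition~\ref{proposition:model} on a domain $X'\Subset X$ meeting $D$, and denote the resulting maps on $Z$ by $\widehat\eta_{jm}$.
	Then $\det(\widehat\eta_{11},\dots,\widehat\eta_{n1})=P/h^k$ for some $k$ and some $P\in R[\zeta,\omega]$ with $P(x,F,G)\neq0$.
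	For a trivializing ball $V\subset D\cap X'$, apply Lemma~\ref{lemma:specialization} to the subrings $R\subset R[F,G]$ of $\cO(V)[\tau]$ and to the element $h(x,F)P(x,F,G)$.
	We obtain $0\neq b\in R$ such that, over every $p\in X'$ with $b(p)\neq0$, there is a point $(p,\zeta,\omega)\in Z$ at which this determinant is nonzero.

	Fix such a point $p$ in the closure of $D$.
	By Fubini's theorem, almost every slice of a thin set is thin.
	Perturbing $(\zeta,\omega)$, we may thus assume that $\Sigma_\zeta=\{x:(x,\zeta)\in\Sigma\}$ is thin.
	Let $x\mapsto(x,\zeta,\omega(x))$ be the local section of $Z$ through $(p,\zeta,\omega)$.
	In the chart $\pi$, the series
	\[
		c_j(x,\lambda)=x+\sum_{m\geq1}\widehat\eta_{jm}(x,\zeta,\omega(x))\,\lambda^m
	\]
	define holomorphic maps to $X$ on a product neighborhood of $(p,0)$.
	If $x\in D\setminus\Sigma_\zeta$, then $\pi\circ c_j(x,\cdot)$ is a disc of the form $\lambda\mapsto s_j(\lambda v_j)$ by Proposition~\ref{proposition:model}\,(3).
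	This disc lies in $\Omega\cap U$ and passes through $x$, so it lies in $D$.
	By uniqueness of lifts, $c_j(x,\cdot)$ takes values in $D$.

	For $(x,\lambda)$ near $(p,0)\in X\times\C^n$, put $\Psi_0=x$ and $\Psi_j=c_j(\Psi_{j-1},\lambda_j)$.
	These maps are submersions, so $\bigcup_{j<n}\Psi_j^{-1}(\Sigma_\zeta)$ is thin.
	Choose $x\in D$ close to $p$ such that its slice over $x$ is thin.
	For $\lambda$ outside this slice, induction on $j$ gives $\Psi_n(x,\lambda)\in D$.
	By the nonvanishing of the determinant, $\Psi_n(x,\cdot)$ maps a neighborhood of $0$ biholomorphically onto a neighborhood of $p$.
	Hence $X\setminus D$ is thin near $p$, and $p$ is an interior point of $\overline D$.
	As $X'\setminus\{b=0\}$ is connected and meets $D$, it lies in $\overline D$, and $X'\setminus D$ is thin.

	Therefore $X\setminus D$ is thin.
	As in the proof of Theorem~\ref{theorem:main}, the density of $D$ implies that $\pi$ is injective and that the Stein domains $\pi(X)$ belonging to different components $D$ are disjoint.
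	Their union is the required Stein open set.
	It lies in $\operatorname{int}\overline\Omega$, so it equals $\Omega\cap U$ when $\Omega=\operatorname{int}\overline\Omega$.
	This excludes $\C^n\setminus\overline{\B^n}$ for $n\geq2$.
	For $\Omega=\C^n\setminus\mathbb R^n$, $n\geq2$, and a ball $U$ centered at the origin, the Stein open set would be all of $U$, because holomorphic functions extend across $\mathbb R^n$.
	But $U\cap\mathbb R^n$ is not thin, since a nowhere dense analytic set meets $\mathbb R^n$ in a set of $n$-dimensional measure zero.
\end{proof}

\end{document}
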